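\documentclass[a4paper,10pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}

\begin{document}

\title{Outer bi-Lipschitz classification of semialgebraic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{bi-Lipschitz classification, outer distance, threefolds, ambient equivalence}
\subjclass[2020]{14P10; 14B05; 51F30}

\begin{abstract}
We classify germs of closed semialgebraic sets of dimension at most three, with arbitrary singularities, up to bi-Lipschitz homeomorphisms for the outer distance. The complete invariant is a finite tree decorated with coverings of compact surfaces, permutations and rational exponents. The homeomorphisms are not assumed to be semialgebraic. As consequences we obtain the inner classification in the same dimensions, the outer classification at infinity, and the ambient classification of all semialgebraic surface germs in $\R^3$.
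\end{abstract}

\maketitle

\section{Introduction}

The bi-Lipschitz classification of real surface singularities starts from a result of 1999 \cite{B}, which for isolated singularities reads as follows.

\begin{theorem}[Birbrair]
A semialgebraic surface germ with an isolated singularity and connected link is bi-Lipschitz homeomorphic, for the inner distance, to the horn $\{x^2+y^2=z^{2\beta},\ z\ge0\}$ for exactly one rational number $\beta\ge1$.
\end{theorem}

Fernandes and Sampaio \cite{FS} made this theorem global by attaching an exponent to each end of a surface. Both results concern dimension two and the inner distance, which is measured along paths. Our aim is to pass to dimension three and to the outer distance, the one induced by $\R^n$.

The outer classification contains the inner one \cite{BMo} and is much harder. It was obtained for curves in \cite{BF}. For surfaces it is the subject of a programme of Birbrair and Gabrielov \cite{BG2}, pursued through pizzas \cite{BFGG}, snakes \cite{GS} and normal pairs of H\"older triangles \cite{BG3}. The ambient classification of surfaces is finer still, even in $\R^3$ \cite{BG1}. Birbrair and Medeiros \cite{BMe} settled it in $\R^3$ for normally embedded surfaces with an isolated singularity. In higher dimension there are finiteness theorems \cite{Mo,V1}, and a thick-thin decomposition for isolated singularities \cite{BFG}. Valette's Lipschitz triangulations \cite{V1} describe every germ by finite data, but do not say when two descriptions define the same germ. Complete inner classifications are known for complex surfaces \cite{BNP,Ch}. We know of no earlier outer classification in real dimension three.

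We consider pairs $(X,A)$, where $X$ is the germ at the origin of a closed semialgebraic set of dimension at most three and $A\subset X$ is a closed semialgebraic subgerm. To each pair we attach a finite invariant, its \emph{outer Lipschitz code} (Definition~\ref{def:code}).

\begin{theorem}\label{thm:main}
For two such pairs $(X,A)$ and $(X',A')$ the following are equivalent:
\begin{enumerate}
\item there is a germ of outer bi-Lipschitz homeomorphism $(X,A,0)\to(X',A',0)$;
\item the outer Lipschitz codes of the two pairs are equivalent;
\item there is a homeomorphism as in (1) that is semialgebraic and preserves the distance to the origin.
\end{enumerate}
\end{theorem}

The code describes how the link $X\cap\{|x|=t\}$ degenerates as $t\to0$. Away from finitely many places, the link is locally the product of a curve and an interval. These places, seen at all scales, form a finite tree. Each edge carries a family of curves, described by finitely many rational exponents. Each vertex carries a finite covering of a compact surface, with bundles of curves attached along its boundary. After the removable leaves are pruned, what remains is the invariant.

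Organizing a set by the tree of balls in which it is not a product is an idea from Halupczok's non-archimedean stratifications \cite{H}, and the division into pieces follows the spirit of \cite{BNP}. The passage between a germ and its family of links is due to Valette \cite{V2}. Section~\ref{sec:curves} treats curves, Section~\ref{sec:links} gives the normal form of a link, and Section~\ref{sec:class} proves Theorem~\ref{thm:main} and its inner, ambient and asymptotic consequences.

\section{Preliminaries}

Every space below is a metric space with a closed \emph{marked} subset, possibly empty. Subsets of $\R^n$ carry the outer distance, and products carry the sum of the distances. A \emph{lipeomorphism} is a bi-Lipschitz homeomorphism that matches the marked subsets. The \emph{link} of $(X,A)$ is the family $M=(M_t)$, where $M_t=X\cap\{|x|=t\}$ and the points of $A$ are marked.

\subsection{Families and scales}

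Spaces, maps and \emph{lengths} (non-negative numbers) depend on a parameter, which we usually omit. Constants, including Lipschitz constants, do not. We write $a\lesssim b$ if $a\le Cb$ for a constant $C$, $a\asymp b$ if $a\lesssim b\lesssim a$, and $a\ll b$ if $a/b\to0$. The letters $R$ and $\varepsilon$ denote large and small constants. We use three kinds of parameter.
\begin{enumerate}
\item A number $t\to0^+$.
\item A pair $(t,r)$ in a \emph{sector} $Rt^\beta\le r\le t^\alpha/R$, where $r>0$ and $1\le\alpha<\beta\le\infty$ are rational or infinite. The limit meant in $\ll$ is $t\to0$, $t^\beta/r\to0$, $r/t^\alpha\to0$. A sequence with these properties is \emph{deep} in the sector. The \emph{ends} of the sector are $r=t^\alpha/R$ and, if $\beta<\infty$, $r=Rt^\beta$. There the parameter is of the first kind.
\item An integer $k\to\infty$. We pass to subsequences freely, so any two lengths satisfy one of $\ll$, $\asymp$, $\gg$.
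\end{enumerate}
In the first two cases all objects are semialgebraic in the parameter. A statement holds \emph{at generic scales} if finitely many exponents cut the range of $r$ into sectors on each of which it holds.

\begin{theorem}[Preparation \cite{DS}]\label{thm:prep}
Let $\varphi(p,y)$ be a semialgebraic function, with $y\in\R$. Its domain has a finite cell decomposition such that, on each cell that is open in the $y$-direction, either $\varphi=0$ or $|\varphi|\asymp c(p)|y-\theta(p)|^\mu$. Here $\mu\in\Q$, the functions $c,\theta$ are semialgebraic, and the graph of $\theta$ misses the cell.
\end{theorem}

Given finitely many functions, call \emph{walls} the endpoints of these cells and the values of the $\theta$'s. Let $w$ be the distance from $y$ to the nearest wall. On each half of an interval between consecutive walls, each function is zero or satisfies
\begin{equation}\label{eq:wall}
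|\varphi|\asymp c\,\max(w,c')^\mu ,
\end{equation}
with $c,c'$ depending only on $p$. In particular, at generic scales finitely many semialgebraic functions of $(t,r)$ are zero or $\asymp$ monomials $t^pr^q$, and any two are comparable.

\begin{theorem}[Valette {\cite[Theorem 2.2]{V3}}]\label{thm:valette}
A semialgebraic family of subsets of $\R^n$ with empty interior is carried, by a uniformly bi-Lipschitz semialgebraic family of homeomorphisms of $\R^n$, into the union of the graphs of finitely many uniformly Lipschitz semialgebraic functions $\xi_1\le\dots\le\xi_m$ on $\R^{n-1}$.
\end{theorem}

Apply this successively to a family of dimension at most $d$ and to its projections. Up to a lipeomorphism, the family then lies in the graphs of finitely many Lipschitz maps $\eta_j$ defined on $\R^d$. With $D_{jl}=|\eta_j-\eta_l|$ we have
\begin{equation}\label{eq:graphs}
|(p,\eta_j(p))-(p',\eta_l(p'))|\asymp|p-p'|+D_{jl}(p).
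\end{equation}

The next lemma is a form of the argument of \cite{V2}.

\begin{lemma}\label{lem:speed}
Let $N$ be a compact polyhedron. Let $\Phi_{t,r}\colon N\to\R^n$ be a semialgebraic family of maps with Lipschitz constant $\lesssim r$ and values within distance $\lesssim r$ of a point $z(t)$. At generic scales, the curves $r\mapsto\Phi_{t,r}(c)$ have speed $\lesssim1$, uniformly in $c$. The same holds for a family $\Phi_t$, with $t$ in place of $r$ and $z=0$.
\end{lemma}

\begin{proof}
If $g(t,r)$ is semialgebraic and $|g|\lesssim r$, then $|\partial_rg|\lesssim1$ at generic scales. Indeed $\partial_rg$ is then monotone on $[r/2,2r]$, so it is bounded by difference quotients.

Let $v(c)=\limsup_{r'\to r}|\Phi_{t,r'}(c)-\Phi_{t,r}(c)|/|r'-r|$. Choose $c(r)=c(t,r)$ semialgebraically with $v(c(r))\ge\min(1/t,\frac12\sup v)$. Apply the first remark to $r\,c(r)$ and to $\Phi_{t,r}(c(r))-z(t)$. For $r'$ near $r$ we get
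\[
|\Phi_{t,r'}(c(r))-\Phi_{t,r}(c(r))|\lesssim r|c(r)-c(r')|+|\Phi_{t,r'}(c(r'))-\Phi_{t,r}(c(r))|\lesssim|r-r'|.
\]
Hence $\sup v\lesssim1$. The last assertion is proved in the same way.
\end{proof}

\subsection{Decompositions}

A \emph{scaled tree} is a finite rooted tree $T$ whose vertices have \emph{heights} $a_v\ge0$, with $a_w\ll a_v$ and $a_w\le a_v/2$ whenever $w$ is a child of $v$. The edge from $w$ to $v$ is identified with $[a_w,a_v]$. This gives $T$ a height function and a path distance $d_T$.

\begin{definition}\label{def:dec}
A \emph{decomposition} of a space $N$ is a map $\tau$ from $N$ to a scaled tree with the following properties. The \emph{gauge} $\rho(x)$ is the height of $\tau(x)$.
\begin{enumerate}
\item[(a)] If $N\neq\emptyset$, the fibre over each leaf $w$ contains a point $z_w$.
\item[(b)] $d_T(\tau x,\tau y)\lesssim d(x,y)\lesssim d_T(\tau x,\tau y)+\rho(x)$.
\item[(c)] For each edge $e$, the closure of the preimage of its interior is parametrized by $G_e\times[a_w,a_v]$, where $G_e$ is a fixed compact polyhedron and $G_e\times\{0\}$ is collapsed if $a_w=0$. The second coordinate is $\rho$, and the curves $\{c\}\times[a_w,a_v]$ have speed $\lesssim1$.
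\end{enumerate}
The fibres over vertices are \emph{blocks}, the sets in (c) are \emph{annuli}, and the sets $G_e\times\{r\}$ are \emph{slices}. A block of height $0$ is a point. To \emph{subdivide} an edge at a height $a$, with $a_w\ll a\ll a_v$, is to declare $G_e\times[a,2a]$ a block.
\end{definition}

\begin{lemma}[Gluing]\label{lem:glue}
The distance of $N$ is determined, up to $\asymp$, by the tree, the parametrizations, and the distances in the blocks and slices. In particular, suppose that a bijection covers an isomorphism of trees that is affine on edges and preserves heights up to $\asymp$. If it is a lipeomorphism on each block and each annulus, then it is a lipeomorphism.
\end{lemma}

\begin{proof}
If $d_T(\tau x,\tau y)\ge\rho(x)/4$, then $d(x,y)\asymp d_T(\tau x,\tau y)$ by (b). Otherwise the path from $\tau x$ to $\tau y$ contains at most one vertex. Slide $x$ and $y$ along the curves of (c) to points $x',y'$ of the block over that vertex, or of a common slice if there is no vertex. The distance travelled is $\lesssim d_T(\tau x,\tau y)$, so $d(x,y)\asymp d_T(\tau x,\tau y)+d(x',y')$.
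\end{proof}

\begin{lemma}\label{lem:zones}
Let $Z\subset N$ be finite and let $\tilde\rho\asymp d(\cdot,Z)$ be a Lipschitz function. Let $a_0\gg\dots\gg a_m$ be lengths, called levels, such that $\operatorname{diam}N\lesssim a_0$ and every nonzero distance in $Z$ is $\asymp$ a level. For a large constant $R$, call $\{a_i/R\le\tilde\rho\le Ra_i\}$ the $i$-th zone. Then there is a map $\tau$ satisfying (a) and (b), with $\rho\asymp\tilde\rho$, whose blocks partition $Z$ and the zones.
\end{lemma}

\begin{proof}
The vertices of height $a_i$ are the classes of $Z$ for the relation $d\lesssim a_i$, and the leaves are the points of $Z$, with height $0$. Send a point of the $i$-th zone to the class of a nearest point of $Z$. Send a point lying below this zone and above the next to the edge determined by a nearest point of $Z$, at a height affine in $\tilde\rho$. For large $R$ this is well defined, and points over distinct edges issuing downwards from a vertex of height $a_i$ are at distance $\asymp a_i$. Since $\tilde\rho$ is Lipschitz, (b) follows.
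\end{proof}

A map $f$ between decomposed spaces is \emph{tame} if it is Lipschitz, $f(x)$ is marked exactly when $x$ is, and $\rho'\circ f\asymp\rho$. A \emph{tame homotopy} is a continuous family of maps that are tame with uniform constants. A \emph{tame equivalence} is a tame map with a tame inverse up to tame homotopy.

\begin{lemma}\label{lem:trees}
Let $f$ be a tame equivalence between spaces with the same root height. After subdividing edges, the two trees can be identified so that $\tau(x)$ and $\tau'(f(x))$ are always joined by a path of heights $\asymp\rho(x)$.
\end{lemma}

\begin{proof}
By (b), $\rho(x)\asymp\min_w(a_w+d(x,z_w))$, where $w$ runs over the leaves. Also $d(z_w,z_{w_1})$ is $\asymp$ the height of the lowest vertex above $w$ and $w_1$. So $f(z_w)$ lies within $\lesssim a_w$ of some $z_{w'}$ with $a_{w'}\lesssim a_w$, and a tame homotopy keeps $z_w$ within $\lesssim a_w$ of itself. Using the homotopy inverse, we see that $w\mapsto w'$ is a bijection preserving, up to $\asymp$, the heights and the mutual distances of the leaves. These determine a scaled tree up to subdivision. Finally, if $w$ lies below $\tau(x)$, then $f(x)$ has gauge $\asymp\rho(x)$ and lies within $\lesssim\rho(x)$ of $z_{w'}$.
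\end{proof}

\subsection{Stacks}

\begin{definition}
A \emph{stack} of scale $a$ is a finite covering $S\to\bar S$ of compact piecewise linear (PL) manifolds of dimension one or two, with a locally constant marking of $S$ and locally constant lengths $0<\delta(x,y)\ll a$ for distinct points $x,y$ of a fibre. The manifolds may be empty or disconnected and may have boundary. Put $\delta(x,x)=0$ and fix a PL metric on $\bar S$. The distance on $S$ must satisfy
\[
d(x,y)\asymp a|\bar x-\bar y|+\delta(x,y')
\]
when $\bar x,\bar y$ are close, where $y'$ is the point over $\bar x$ on the local sheet of $y$. Otherwise $d(x,y)\asymp a$. An \emph{isomorphism} of stacks is a PL isomorphism of coverings that preserves the marking and, up to $\asymp$, the lengths. It is a lipeomorphism.
\end{definition}

A Lipschitz map $f\colon S\to S'$ between stacks of the same scale can be \emph{averaged}. The image of a fibre projects to a subset of $\bar S'$ whose diameter tends to zero. Embed $\bar S'$ in a Euclidean space as a neighbourhood retract. The retracted mean of this subset defines a map $\bar f\colon\bar S\to\bar S'$. Moving $f(x)$ slightly along its sheet gives a lift $\tilde f$ of $\bar f$. Both depend continuously on $f$.

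Suppose that $f$ is a homotopy equivalence, with Lipschitz inverse and uniformly Lipschitz homotopies. Averaging these too, we see that $\bar f$ is a homotopy equivalence and $\tilde f$ is bijective on fibres. Moreover $\delta'(\tilde fx,\tilde fy)\lesssim\delta(x,y)$ because $f$ is Lipschitz. By symmetry $\tilde f$ preserves $\delta$.

\section{Lipeomorphisms between curves}\label{sec:curves}

A \emph{curve} is a compact set of dimension at most one.

\begin{definition}
A \emph{diagram} $\Delta$ of a curve is a decomposition with the following properties.
\begin{enumerate}
\item[(i)] Each $G_e$ is finite. The corresponding arcs, the \emph{strands} of $e$, have constant marking. Two strands $i\ne j$ are at distance $\delta_{ij}(r)\asymp c_{ij}r^{\mu_{ij}}$ at height $r$, with $\mu_{ij}\in\Q$.
\item[(ii)] Each block of positive height $a_v$ is a one-dimensional stack of scale $a_v$. Its boundary is the union of the end slices of the adjacent edges, and each of these is a union of fibres.
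\end{enumerate}
We record the tree, the stacks, the strands, their incidences and markings, the exponents $\mu_{ij}$, and all lengths up to $\asymp$.
\end{definition}

By Lemma~\ref{lem:glue}, these data determine the distance on the underlying graph $|\Delta|$ up to $\asymp$. An \emph{isomorphism} of diagrams consists of an isomorphism of trees, bijections of strands and isomorphisms of stacks that respect all the data. Isomorphisms of stacks are taken up to isotopy, so there are finitely many isomorphisms of diagrams. Each is represented by a \emph{standard map}, which is PL on the stacks and affine on the strands. Standard maps are lipeomorphisms.

A \emph{bead} of scale $a_v$ is the part of a curve lying over an edge $[a_w,a_v]$, its \emph{top edge}, and over everything below that edge.

Let $w$ be a leaf other than the root, with edge $e=[a_w,a_v]$. We call $w$ \emph{removable} in two cases.
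\begin{itemize}
\item $a_w>0$, and the strands of $e$ split into sets $F^+,F^-$ such that every component of the stack at $w$ is an arc joining $F^+$ to $F^-$, $\mu_{ij}=0$ within each set, and $\delta_{ij}(r)\asymp r$ between the sets.
\item $a_w=0$, the edge has exactly two strands, $\delta_{12}(r)\asymp r$, and the marking of the bead is constant.
\end{itemize}
In both cases Lemma~\ref{lem:glue} identifies the bead with $F\times[-a_v,a_v]$ for a finite space $F$. We can then add it to the stack at $v$ and erase $w$.

A vertex other than the root is \emph{redundant} if it has one child, its stack consists of arcs joining the two adjacent edges, and the exponents $\mu_{ij}$ agree on these edges. It can be erased too. A diagram or bead is \emph{reduced} if it has no removable leaf and no redundant vertex.

\begin{proposition}\label{prop:curve}
A semialgebraic family of curves of diameter $\lesssim t$, with parameter $t$, has a reduced diagram of root height $t$. A family of diameter $\lesssim r$, with parameter $(t,r)$, has at generic scales a reduced diagram of root height $r$. In both cases the lengths are monomials.
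\end{proposition}

\begin{proof}
By Theorem~\ref{thm:valette} we may assume that the curve lies in the graphs of Lipschitz maps $\eta_j$ of one variable. Choose walls for the functions $D_{jl}$, including the points where a graph enters or leaves the curve or its marked subset. Let $Z$ be the set of points of the curve over the walls. At generic scales the combinatorics is constant, and the gaps between walls, the numbers $c,c'$ in \eqref{eq:wall} and the distances in $Z$ are comparable monomials.

Apply Lemma~\ref{lem:zones} with $\tilde\rho=w$. As levels take the root height and those gaps, numbers $c'$ and distances that are smaller. Over a component of the $i$-th zone each $D_{jl}$ is $\asymp$ a constant. By \eqref{eq:graphs} the blocks are stacks, two sheets having the same image in the base when $D_{jl}\ll a_i$. Between two zones each $D_{jl}$ is a monomial in $w$. Two strands of one edge either lie over the same interval, or point in opposite directions and are at distance $\asymp w$. So we have a diagram. Erase removable leaves and redundant vertices until none is left.
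\end{proof}

Each point $x$ of a curve with a diagram has a neighbourhood, containing a ball of radius $\gtrsim\rho(x)$, that is lipeomorphic to the product of a finite space and an interval. For reduced diagrams this radius cannot be improved, even after multiplying by $\R^q$.

\begin{lemma}\label{lem:rigid}
Let $C$ be a curve or bead with a reduced diagram, the parameter being a sequence. Let $s\lesssim$ its scale or root height. Suppose that the ball of radius $s$ about $(x,u)\in C\times\R^q$ is lipeomorphic to a subset of $F\times\R^{q+1}$ containing a ball of radius $\gtrsim s$ about the image of $(x,u)$. Here $F$ is a finite marked space of bounded cardinality. Then $s\lesssim\rho(x)$.
\end{lemma}

\begin{proof}
Suppose that $\rho(x)\ll s$. Take a leaf $w$ below $\tau(x)$, with edge $e=[a_w,a_v]$. Choose $s'\gg a_w$ so small that $s'\ll s$, $s'\ll a_v$, and every distance in $F$ is $\lesssim a_w$ or $\gg s'$. Let $F_0\subset F$ be the set of points within $\lesssim a_w$ of the $F$-coordinate of the image of $(z_w,u)$.

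Let $B_R$ be the part of the bead over $e$ with heights at most $Rs'$. As $R$ grows, the products of $B_R$ with balls of radius $Rs'$ are interleaved with the products of $F_0$ with balls of radius $Rs'$. Within each of these two families the inclusions are homotopy equivalences. Hence the bead has $|F_0|$ components, all contractible. Below its top, its product with $\R^q$ is a manifold without boundary with locally constant marking. So each component is an arc of constant marking with both ends on $e$. If $a_w=0$, there is one such arc.

Take a point at height $s'$ on a strand $i$, and a ball of radius $\varepsilon s'$ about it in $C\times\R^q$. Its components correspond to $i$ and the strands $j$ with $\delta_{ij}(s')\ll s'$. They also correspond to the points of $F_0$, with the same mutual distances. So the strands fall into classes, each containing exactly one end of each arc, and there are two classes. Within a class $\delta_{ij}(s')$ is $\asymp$ a distance in $F_0$, and between the classes it is $\asymp s'$. This holds for every admissible $s'$, so $w$ is removable, a contradiction.
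\end{proof}

In particular, a lipeomorphism between curves with reduced diagrams and the same root height is a tame equivalence. The next result extends the lipeotopy of circles in \cite{FS}.

\begin{proposition}\label{prop:class}
Let $f$ be a tame equivalence between curves with reduced diagrams and the same root height, the parameter being a sequence. There is a unique isomorphism $[f]$ of the diagrams, the \emph{class} of $f$, whose standard map is tamely homotopic to $f$.

If $f$ is a lipeomorphism, the homotopy can be taken through lipeomorphisms, with speed $\lesssim\rho$, and semialgebraic if $f$ is. The same statements hold for beads of scale $a$ at heights $\ll a$, if the maps and homotopies are only given at those heights.
\end{proposition}

\begin{proof}
\emph{The isomorphism.} Subdivide as in Lemma~\ref{lem:trees}. Let $e=[a_w,a_v]$ and $a_w\ll r\ll a_v$. The strands are the components of the part of the annulus with heights $\asymp r$, and tame homotopies stay in that part. So $f$ induces a bijection of strands, independent of $r$ by continuity. Since $f$ and its homotopy inverse are Lipschitz, this bijection preserves $\delta_{ij}(r)$ for all such $r$. Hence it preserves $c_{ij}$ and $\mu_{ij}$.

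At a vertex of positive height, prolong the arcs of the stack along the adjacent strands. Then $f$ induces a bijection of these arcs, compatible with the bijections of strands. This defines an isomorphism of stacks over the arcs of the base. Over the circles of the base, averaging gives a map of coverings that is bijective on fibres, preserves $\delta$, and has degree $\pm1$ on the base. Deform the base map to a PL homeomorphism and lift the deformation.

We obtain an isomorphism $\alpha$. It matches the redundant vertices, so it is an isomorphism of the original diagrams. The construction depends only on the tame homotopy class of $f$, and it recovers each isomorphism from its standard map. This proves uniqueness.

\emph{The homotopy.} Replace $f$ by $\alpha^{-1}f$. Measure arclength by the height on strands, and by $a_v$ times the length in the base on stacks. Each $c$ with $\rho(c)>0$ is joined to $f(c)$ by a path of length $\lesssim\rho(c)$, with gauge $\asymp\rho(c)$, depending continuously on $c$. The path runs along a strand or a prolonged arc. On a circle of a stack it is given by a deformation of $\tilde f$ to the identity through maps of coverings. Let $H_s(c)$ be the point at the fraction $s$ of this path, and put $H_s(c)=c$ if $\rho(c)=0$.

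Since $H_s$ moves $c$ by $\lesssim\rho(c)$, it is Lipschitz on pairs with $d(c,c')\ge\varepsilon\rho(c)$. Closer pairs lie on one branch, or on two branches that run side by side along the whole of their paths. Two such branches have a common arclength coordinate $y$, taken on the universal cover for circles, and stay at a distance $\delta$ that is constant up to $\asymp$. Distances between nearby points on them are $\asymp\delta+|y-y'|$, and
\[
y\circ H_s=(1-s)y+s\,y\circ f .
\]
So $H_s$ is Lipschitz, and the homotopy is tame.

If $f$ is a lipeomorphism, then $y\circ f$ is increasing and bi-Lipschitz on each branch. Hence so is $y\circ H_s$, and $H_s$ is a homeomorphism. On two branches side by side, points with the same $y$ go to points whose coordinates differ by $\lesssim\delta$. So $H_s$ is bi-Lipschitz on the ball of radius $\varepsilon\rho(c)$ about $c$, and maps it onto a set containing a ball of comparable radius about $H_s(c)$. As $H_s^{-1}$ also moves points by $\lesssim\rho$, it is Lipschitz. The argument for beads is the same.
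\end{proof}

For a semialgebraic family of lipeomorphisms with parameter $t$, this construction is semialgebraic in $t$. So the class and the isotopy are defined for all small $t$.

Now let $\Delta$ be a reduced diagram over a sector. At an end of the sector some relations $\ll$ become $\asymp$. Merge the adjacent vertices and edges that now have the same height into one stack, split the fibres whose lengths are no longer small, and reduce. The result is a reduced diagram of the curve at that end, the \emph{specialization} of $\Delta$. The standard map of an isomorphism $\alpha\colon\Delta\to\Delta'$ is still a lipeomorphism at the end. Its class there is the \emph{specialization} of $\alpha$.

\begin{lemma}\label{lem:special}
Consider a homotopy at an end of the sector that starts at the standard map of $\alpha$ and is tame for the gauges of $\Delta$ and $\Delta'$. Then it is tame for the gauges of their specializations.
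\end{lemma}

\begin{proof}
Let $\rho,\rho'$ be the gauges of $\Delta,\Delta'$ and $\hat\rho,\hat\rho'$ those of the specializations. Lemma~\ref{lem:rigid} gives $\hat\rho\gtrsim\rho$, $\hat\rho'\gtrsim\rho'$ and $\hat\rho'\circ\alpha\asymp\hat\rho$. The track of a point $c$ is connected and has $\rho'\asymp\rho(c)$, so its diameter is $\lesssim\rho(c)$. Along it $\hat\rho'\gtrsim\rho(c)$, and $\hat\rho'$ varies by $\lesssim\rho(c)$. Hence $\hat\rho'\asymp\hat\rho(c)$ on the track.
\end{proof}

\section{Links of semialgebraic threefolds in $\R^n$}\label{sec:links}

\subsection{Tubes and blocks}

A \emph{tube} of scale $a$ is a product $B\times[0,a]$, where $B$ is a reduced bead of scale $a$, or the space obtained by gluing the two ends of this product by a standard automorphism of $B$. It is a bundle of beads over an interval or circle $J$, and it defines a local system of diagrams on $J$. The tops of the strands of the top edge sweep out its \emph{side}, a one-dimensional stack that covers $J$.

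\begin{definition}
A \emph{$2$-block} of scale $a$ is a space $P$ of diameter $\lesssim a$ that is the union of a two-dimensional stack $S$ and of finitely many tubes at mutual distances $\gtrsim a$, all of scale $a$. Each tube meets $S$ in its side, which is identified with a union of fibres in $\partial S$ by an isomorphism of stacks. The function $\sigma$, equal to the gauge of the bead on each tube and to $a$ on $S$, must be Lipschitz.
\end{definition}

As in Lemma~\ref{lem:glue}, these data determine the distance on $P$. The closure of the rest of $\partial S$ consists of the \emph{cuts}. The cuts and the beads over the endpoints of the intervals $J$ form the \emph{boundary} $\partial P$. It is a curve with a reduced diagram, whose root block is formed by the cuts. It has a product collar of width $\asymp a$.

An \emph{isomorphism} of $2$-blocks consists of PL homeomorphisms of the manifolds $J$, isomorphisms of the local systems over them, and an isomorphism of the stacks that agrees with these on the sides. It induces an isomorphism of the boundary diagrams. It is realized by a semialgebraic lipeomorphism that is standard on the boundary. For a tube over a circle, one closes up the map with an isotopy of standard maps, which does not move the strands.

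\begin{definition}\label{def:diagram}
A \emph{diagram} of a link $M$ is a decomposition of root height $t$ with the following properties.
\begin{enumerate}
\item[(i)] Each block $P_v$ of positive height $a_v$ is a $2$-block of scale $a_v$.
\item[(ii)] For each edge $e$, the slices form a curve over the sector of $e$, with a reduced diagram $\Delta_e$ of root height $r$ and monomial lengths, and $G_e=|\Delta_e|$. Here the sector is rescaled affinely so that its ends are $r=a_w$ and $r=a_v$.
\item[(iii)] The end slices of the edges adjacent to $v$ partition $\partial P_v$ into unions of whole fibres and whole beads.
\end{enumerate}
We record the tree, the $2$-blocks up to isomorphism, the diagrams $\Delta_e$, and the markings of the blocks of height $0$. For each identification in (iii) we record only its class, an isomorphism between the specialization of $\Delta_e$ and a part of the diagram of $\partial P_v$.

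An \emph{isomorphism} of diagrams consists of an isomorphism of scaled trees that respects these markings, isomorphisms of the $2$-blocks, and isomorphisms $\alpha_e$ of the $\Delta_e$. Under the recorded classes, the specializations of the $\alpha_e$ must agree with the isomorphisms induced on the boundaries of the blocks.
\end{definition}

Thus a diagram consists of finitely many trees, coverings of compact manifolds of dimension at most two, bijections of finite sets and rational exponents. The definition also makes sense when the parameter is a sequence. The lengths of $\Delta_e$ then have the form $cr^\lambda$.

Since the lengths of $\Delta_e$ are monomials, slices at comparable heights are uniformly lipeomorphic through the parametrization. So the part of an annulus with heights $\asymp r$ is the product of a slice and an interval.

\begin{proposition}\label{prop:complete}
An isomorphism between the diagrams of two links is realized by a semialgebraic family of lipeomorphisms. The same holds for the parts lying over a leaf and its edge.
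\end{proposition}

\begin{proof}
On each annulus use the standard map of $\alpha_e$ in every slice. On each block use a lipeomorphism that realizes the given isomorphism. On a common boundary curve these two maps have the same class. By Proposition~\ref{prop:class} they are joined by an isotopy of lipeomorphisms with speed $\lesssim a_v$. Running this isotopy across the collar of the block, whose width is $\asymp a_v$, makes the two maps agree. Now apply Lemma~\ref{lem:glue}.
\end{proof}

Let $B$ be a bead of scale $a$ with top edge $[b,a]$ and set of top strands $F$. We allow its lower vertex on this edge to be redundant or removable, and assume that it is otherwise reduced. Put $B_r=\{\rho\le r\}$. On $B\times[-a,a]$ the function $\max(\rho(c),|x|,b)$ defines a decomposition with one edge $[b,a]$ and one block $B_b\times[-b,b]$. The slice at height $r$ is
\[
(B_r\times\{\pm r\})\cup(F\times[-r,r]).
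\]
Reducing the slices, we get a diagram, which we call a \emph{pointed product}.

\begin{definition}
A leaf of the diagram of a link, other than the root, is \emph{removable} if the leaf and its edge form a diagram isomorphic to a pointed product. The diagram is \emph{reduced} if it has no removable leaf.
\end{definition}

\subsection{Normal form}

\begin{theorem}\label{thm:normal}
The link of every pair $(X,A)$ with $\dim X\le3$ has a reduced diagram.
\end{theorem}

We first present the link over a plane.

\begin{lemma}\label{lem:present}
Up to a semialgebraic family of lipeomorphisms, $M$ lies in the graphs of Lipschitz maps $\eta_j$ defined on $\R^2$, over a rectangle of size $\lesssim t$. The rectangle is divided into cells by vertical walls $x=x_i$ and by graphs of Lipschitz functions $y=\xi_j(x)$, with the following properties.
\begin{enumerate}
\item[(i)] $M$ and its marked subset are unions of lifts of cells, and each $D_{jl}$ is identically zero or nowhere zero on each cell.
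\item[(ii)] Cut each $2$-cell into quarters by its two midlines. Let $u$ be the horizontal distance to the nearest wall and $w$ the vertical distance to the nearest graph. On each quarter, the height of the cell and the functions $D_{jl}$ are piecewise $\asymp$ monomials in $t,u,w$. They change by bounded factors when $t,u,w$ do.
\end{enumerate}
\end{lemma}

\begin{proof}
Theorem~\ref{thm:valette} gives the maps $\eta_j$. Apply Theorem~\ref{thm:prep} to the $D_{jl}$, once in the variable $y$ and once in the variable $x$. Let $\Gamma\subset\R^2$ be a one-dimensional semialgebraic set containing the boundaries of the resulting cells and the graphs of the $\theta$'s. Include in $\Gamma$ the frontiers of the sets over which a graph of some $\eta_j$ belongs to $M$ or to its marked subset.

On a square of side $\varepsilon\,d(p,\Gamma)$ about a point $p$, each $D_{jl}$ varies by a bounded factor along horizontal and vertical segments. So it varies by a bounded factor on the square. This property survives a bi-Lipschitz change of coordinates in the plane. By Theorem~\ref{thm:valette} we may therefore assume that $\Gamma$ lies in the graphs of Lipschitz functions $\xi_1\le\dots\le\xi_m$. Truncate these to a rectangle containing the projection of $M$, and add its horizontal sides.

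For fixed $(t,x)$, each $D_{jl}$ now changes by a bounded factor when $w$ does. Prepare it again, in the variable $w$. On a resulting interval whose endpoints have ratio at most $16$, it is $\asymp$ a function of $(t,x)$. On a longer interval, every $w$ is within a bounded factor of a point where $|w-\theta|\asymp\max(w,|\theta|)$, so $D_{jl}\asymp c\max(w,|\theta|)^\mu$. Thus $D_{jl}$ is piecewise $\asymp c(t,x)w^\mu$, with break points that are functions of $(t,x)$.

Choose the walls so that \eqref{eq:wall} holds for these coefficients and break points and for the differences $\xi_{j+1}-\xi_j$. This gives (ii). Add the finitely many walls needed for (i) on the graphs of the $\xi_j$.
\end{proof}

On a quarter cell we use the coordinates $(\xi,\eta)\in[0,1]^2$, where $\xi$ is proportional to $u$ and, for fixed $u$, $\eta$ is proportional to $w$.

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
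\emph{The tree.} On a quarter cell, let $t^b$ be $\asymp$ the width of the cell. Let $t^c$ be $\asymp$ the length of its side at $\xi=0$, with $t^c=0$ if that side is a point. Put
\[
\tilde\rho=\max(t^b\xi,\ t^c\eta).
\]
The height of a cell is a Lipschitz function of $x$. So the exponents $c$ at its two sides can differ only if both are at least $b$, and $\tilde\rho$ is continuous. The height is $\asymp t^c$ where $u\lesssim t^c$, and $\lesssim u$ elsewhere. So $\tilde\rho$ is Lipschitz and $\tilde\rho\asymp\max(u,w)$. On $M$ this is $\asymp$ the distance to the set $Z$ of points over the vertices of the cells.

Apply Lemma~\ref{lem:zones}, with $t$, all $t^b$ and $t^c$, and the distances in $Z$ among the levels. The slices between two zones are curves of diameter $\lesssim r$. At generic scales they have reduced diagrams, by Proposition~\ref{prop:curve}. By Lemma~\ref{lem:speed}, their parametrizations then satisfy Definition~\ref{def:dec}(c) at generic scales. Add the finitely many exceptional scales to the levels and take $R$ large. The annuli are now as required.

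\emph{The blocks.} Fix a level $a$. Its zone meets a quarter cell in one of the following sets.
\begin{itemize}
\item If $t^b,t^c\ge a$, an L-shaped polygon of size $\asymp a$ in both directions.
\item If $t^c<a\le t^b$, a rectangle of width $\asymp a$, whose height is $\lesssim a$ and constant up to $\asymp$.
\item If $t^b<a\le t^c$, a rectangle of height $\asymp a$ and width $\ll a$.
\item Otherwise, the empty set.
\end{itemize}
After rescaling $\xi$ and $\eta$, these polygons and their gluings do not depend on $t$. Call a rectangle thin if its short direction is $\ll a$. Let $U$ be the union of the thin rectangles and of coordinate collars, of width $\asymp\varepsilon a$, of the edges of cells in the other polygons.

The zone contains no vertex of a cell. So each component of $U$ is a product $I\times J$, where $J$ is an interval of length $\asymp a$ running along horizontal or vertical edges and $I$ is a transversal interval. By Lemma~\ref{lem:present}(ii), the widths of the rectangles and the $D_{jl}$ are independent of the $J$-coordinate up to $\asymp$. By \eqref{eq:graphs}, the part of $M$ over $I\times J$ is the product of $J$ and a curve over $I$.

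The edges cross $I$ in a set of diameter $\ll a$, and the $D_{jl}$ are piecewise monomials in the distance to this set. The proof of Proposition~\ref{prop:curve} shows that, for small $\varepsilon$, the curve over $I$ is a union of beads at mutual distances $\gtrsim a$. On each component of the complement of $U$ in the zone, every $D_{jl}$ is $\asymp$ a constant, so the part of $M$ over it is a stack. Reduce the beads. If a whole bead becomes the product of a finite space and an interval, add its product with $J$ to the stack. The blocks are now $2$-blocks, and we have a diagram.

\emph{Reduction.} Let $w$ be a removable leaf with parent $v$. By Proposition~\ref{prop:complete}, the part of $M$ over $w$ and its edge is lipeomorphic to $B\times[-a_v,a_v]$. After reducing $B$, this is a stack, or a $2$-block whose stack is the product of $[-a_v,a_v]$ with the upper halves of the top strands. It is attached to $P_v$ by a lipeomorphism of boundary curves. By Proposition~\ref{prop:class}, an isotopy in its collar makes the attaching map standard. Then stacks are glued to stacks and tubes to tubes. By Lemma~\ref{lem:glue} the distance near the seam is that of a product, so the union is a $2$-block. This erases $w$. After finitely many such steps the diagram is reduced.
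\end{proof}

\begin{lemma}\label{lem:cone}
For each constant $R$, the set $X\cap\{t/R\le|x|\le Rt\}$ is lipeomorphic to $M_t\times[t/R,Rt]$, uniformly in $t$, with the norm as second coordinate. A semialgebraic family of lipeomorphisms $M_t\to M'_t$ defines a lipeomorphism of the germs.
\end{lemma}

\begin{proof}
The coordinates $(\xi,\eta)$ on the lifted cells parametrize $M_t$ by maps $\Phi_t$ from a fixed polyhedron, with Lipschitz constant $\lesssim t$. By Lemma~\ref{lem:speed} and the triangle inequality,
\[
|\Phi_t(c)-\Phi_{t'}(c')|\asymp|t-t'|+|\Phi_t(c)-\Phi_t(c')| .
\]
By Lemma~\ref{lem:present}(ii) and \eqref{eq:graphs}, the last term changes by a bounded factor when $t$ does. This proves the first assertion. The displayed estimate also holds for the composite of $\Phi_t$ with the given family, which proves the second.
\end{proof}

\section{Classification of semialgebraic threefolds}\label{sec:class}

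\begin{definition}[Outer Lipschitz code]\label{def:code}
An \emph{outer Lipschitz code} of $(X,A)$ is a reduced diagram of its link. Two codes are \emph{equivalent} if they become isomorphic when the edges of each are subdivided at the heights of the vertices of the other.
\end{definition}

Theorem~\ref{thm:main} shows in particular that all codes of a given pair are equivalent. Our proofs use only that the norm is semialgebraic, Lipschitz and $\asymp$ the distance to the origin. So any function with these properties may be used to define the link.

\begin{example}
In these examples $A=\emptyset$ and $\beta>1$ is rational.
\begin{enumerate}
\item[a)] For $\R^3$ the tree is one vertex, and the block is the one-sheeted stack over the sphere.
\item[b)] For the product of the $\beta$-horn and a line, the root block is one tube over an interval, whose bead is a circle of length $t^\beta$. Two edges, whose slices are circles of length $r^\beta$, lead to two leaves of height $0$.
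\item[c)] Let $p\colon S\to\bar S$ be a covering of closed connected surfaces, of finite degree at least two. Let $i$ and $j$ be PL embeddings of $\bar S$ and $S$ in Euclidean spaces. The germ
\[
\{(t,\ t\,i(p(x)),\ t^\beta j(x)) : x\in S,\ t\ge0\}
\]
has a code with one vertex, whose block is the stack $p$ with $\delta=t^\beta$. So two such germs are lipeomorphic exactly when their exponents are equal and their coverings are topologically equivalent. For the inner distance, each is lipeomorphic to the cone over $S$.
\end{enumerate}
\end{example}

From now on the parameter is a sequence $t=t_k\to0$. A lipeomorphism of germs changes the norm by a bounded factor. By Lemma~\ref{lem:cone} it gives a lipeomorphism $h$ between parts of $M\times\R$ and $M'\times\R$ that contain $M\times[t/R,Rt]$ and $M'\times[t/R,Rt]$, with $R$ as large as we wish. We call $h$ a \emph{stable equivalence}.

Let $f(x)$ be the $M'$-coordinate of $h(x,t)$, and define $g$ in the same way from $h^{-1}$. Slide the $\R$-coordinate of $h(x,t)$ back to $t$, apply $h^{-1}$ and project. This gives a homotopy from the identity to $gf$ through uniformly Lipschitz maps, and there is a similar one for $fg$. Any function on the links that $h$ preserves up to $\asymp$ is also preserved by $f$, $g$ and these homotopies.

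We also need a \emph{local} version. In it $M$ and $M'$ are replaced by the parts over a leaf and its edge, and $h$ is given on a ball of radius $s\gg a_w$ about a point $(z_w,u)$. The maps $f,g$ are then only considered at heights $\ll s$.

\begin{proposition}\label{prop:compare}
If a stable equivalence preserves the gauges up to $\asymp$, then the diagrams become isomorphic after subdividing edges. In the local version, the diagrams formed by the leaves and their edges are isomorphic.
\end{proposition}

\begin{proof}
The map $f$ is a tame equivalence. Identify the trees by Lemma~\ref{lem:trees}. Then $f$ matches the blocks of height $0$, with their markings.

Each point $x$ with $\rho(x)>0$ has a neighbourhood of radius $\asymp\rho(x)$ that is the product of an interval and a piece of a curve with a reduced diagram. Deep in an edge, this curve is the slice. At heights $\asymp a_v$, it is a bead of the block $P_v$ prolonged by collars, or the product of a finite space and an interval. Call the gauge of this curve the \emph{second gauge}. In a block it is $\sigma$. Lemma~\ref{lem:rigid} with $q=2$, applied to $h$ and $h^{-1}$, shows that $h$ preserves the second gauge. So do $f$, $g$ and the homotopies.

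\emph{Edges.} Let $e=[a_w,a_v]$. Restrict $f$ to the slice at height $r$, and project along the parametrization of the annulus to the slice of $M'$ at height $r$. Call this map $f_r$. For every sequence deep in the sector it is a tame equivalence of curves, so Proposition~\ref{prop:class} applies to it.

Arguing by contradiction with sequences, we obtain constants $R_0,L$ with the following properties for large $k$. For each $r\in[R_0a_w,a_v/R_0]$ there is a combinatorial isomorphism $\alpha_r$ that matches the lengths up to the factor $L$ and whose standard map is homotopic to $f_r$, tamely with constant $L$. Moreover $\alpha_r=\alpha_{r'}$ for $r\le r'\le2r$. The latter follows from the uniqueness in Proposition~\ref{prop:class}, since $f_r$ and $f_{r'}$ are tamely homotopic.

So $\alpha_r$ does not depend on $r$, nor, on a subsequence, on $k$. It matches the lengths for all $r$, so it is an isomorphism $\alpha_e\colon\Delta_e\to\Delta'_e$. By Lemma~\ref{lem:special}, at $r=a_v/R_0$, and at $r=R_0a_w$ if $a_w>0$, the class of $f_r$ for the specialized diagrams is the specialization of $\alpha_e$.

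\emph{Blocks.} Fix a vertex of height $a>0$, and take $R_0$ large compared with the distortion of the gauge. Prolong the blocks of $M$ and $M'$ by collars up to the slices just considered. This does not change their isomorphism types. We must construct an isomorphism of $2$-blocks that induces the classes $[f_r]$ on the boundary.

Fix $\varepsilon$ small compared with the constants obtained so far. Regard $\{\sigma\ge\varepsilon a\}$ as the stack $S$ and $\{\sigma\le\varepsilon a\}$ as the union of the tubes. The functions $\rho$ and $\sigma$ are independent collar coordinates along the boundary and along the sides, and our maps change each by a bounded factor. Compose the maps and homotopies with the collapse of sufficiently wide collars onto the boundary and onto the sides. They then preserve the block, its boundary, the stack, the tubes, the cuts and the sides.

So $f$ induces a bijection of tubes. The image of the bead over a point $x\in J$ has small diameter. Hence $f$ defines, up to a small homotopy, a map $\psi\colon J\to J'$, and $\psi$ is a homotopy equivalence respecting boundaries. At heights $\ll a$, the map $f$ gives a tame equivalence from the bead over $x$ to the bead over $\psi(x)$. Its inverse comes from $g$ and transport along $J$. Its class is locally constant in $x$, because moving $x$ is a tame homotopy. Over $\partial J$ this class is the restriction of $[f_r]$.

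Deform $\psi$ to a PL homeomorphism and transport these classes along the deformation. We get isomorphisms of the local systems of beads. They induce isomorphisms on the sides, homotopic to the restrictions of $f$. On the cuts, use the isomorphisms given by the classes $[f_r]$. These agree with the former at the corners, so we have an isomorphism $\partial S\to\partial S'$.

Now average $f$ on $S$. We obtain a homotopy equivalence $\bar f\colon(\bar S,\partial\bar S)\to(\bar S',\partial\bar S')$, with a lift that is bijective on fibres and preserves $\delta$. On the boundary, it is homotopic as a map of coverings to the isomorphism just constructed. Extend this homotopy over a collar.

By Nielsen's theorem \cite[\S5.7]{ZVC}, a homotopy equivalence of compact surfaces that restricts to a homeomorphism of the boundaries is homotopic, relative to the boundary, to a homeomorphism. In our case it may be taken PL. Lifting this homotopy gives an isomorphism of stacks with the prescribed boundary values. This completes the isomorphism of $2$-blocks.

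The construction at an edge or vertex uses $h$ only at comparable heights, so it also proves the local version.
\end{proof}

\begin{proposition}\label{prop:gauge}
A stable equivalence between links with reduced diagrams preserves the gauges up to $\asymp$.
\end{proposition}

\begin{proof}
Otherwise, after exchanging $M$ and $M'$ if necessary, there is a sequence of points $(x,u_0)$ whose gauge is $\ll$ the gauge of their images. Let $w$ be a leaf below $\tau(x)$, with edge $e$, and put $b=a_w$. Then $w$ is not the root. We show that it is removable.

Use the local product structure of $M'$. For some $s\gg b$, a ball of radius $\gg s$ about $(z_w,u_0)$ is mapped by $h$ onto a neighbourhood of the same order of size in $C\times\R^2$. Here $C$ is a piece of a curve with a reduced diagram, whose gauge we denote by $\sigma$. Decrease $s$ so that it is $\ll$ the top height of $e$ and every vertex of $C$ has height $\lesssim b$ or $\gg s$. For $|u-u_0|\le s$ write $h(z_w,u)=(y(u),\zeta(u))$. On a subsequence, one of two cases occurs.

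\emph{Case 1: $\sigma(y(u))\gg b$ for some sequence of values $u$.} A ball of radius $\gg b$ about $(z_w,u)$ is then lipeomorphic to a neighbourhood in $F\times\R^3$, with $F$ finite. By Lemma~\ref{lem:rigid}, the block at $w$ has no tubes and $\Delta_e$ has no beads. So the slices are unions of circles.

Choose $s'$ and $F_0$ as in the proof of Lemma~\ref{lem:rigid}. The same interleaving argument shows that the part of $M$ over $w$ and $e$ has $|F_0|$ components, all contractible. If $b>0$, they are discs. If $b=0$, that part is a cone whose product with $\R$ is a manifold with constant marking, so the slice is one circle.

Compare the components of balls of radius $\varepsilon s'$ at height $s'$ on both sides. Each fibre of the stack of $\Delta_e$ has exactly one point on each circle, and its lengths are the distances in $F_0$, for every admissible $s'$. So $\Delta_e$ is the stack $F_0\times\mathbb S^1$, with lengths independent of $r$. If $b>0$, the block is a stack over discs, and any isomorphism between the boundaries of two such stacks extends over the discs. Hence $w$ and $e$ form the pointed product of the bead $F_0\times(\text{interval})$.

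\emph{Case 2: $\sigma(y(u))\lesssim b$ uniformly in $u$.} The set where $\sigma\lesssim b$ consists of clusters of diameter $\lesssim b$ at mutual distances $\gg s$. By continuity, $y(u)$ stays within $\lesssim b$ of one point $y_0$. Let $B$ be the bead of $C$ containing $y_0$, cut off at height $s$, with a vertex inserted at height $b$ if there is none.

We have $|u-u'|\lesssim|\zeta(u)-\zeta(u')|+b$. So $\zeta$ is bi-Lipschitz on a net of step $Rb$, or on the whole segment if $b=0$. By MacManus's theorem \cite{Ma}, a bi-Lipschitz map from a subset of a line into the plane extends to a bi-Lipschitz homeomorphism of the plane, with a constant depending only on that of the map. Compose $h$ with the inverse of such an extension on the factor $\R^2$. Then $h$ carries the segment $\{z_w\}\times[u_0-s,u_0+s]$ within $\lesssim b$ of a segment of the line $\{(y_0,0)\}\times\R$ in $(B\times\R)\times\R$, and the image is $\lesssim b$-dense in that segment.

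The gauge of $M$ is $\asymp b$ plus the distance to $z_w$. The gauge of the pointed product of $B$ is $\asymp b$ plus the distance to $(y_0,0)$. So $h$ is now a local stable equivalence that preserves the gauges. By Proposition~\ref{prop:compare}, $w$ and $e$ form this pointed product along our sequence. In particular $B$, once reduced, occurs as a bead of $\Delta_e$, so its lengths may be taken to be monomials in $t$. An isomorphism matching monomials along a deep sequence and for all the heights considered matches their exponents. It is therefore valid for all small $t$ and on the whole edge.

In both cases $w$ is removable, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Codes exist by Theorem~\ref{thm:normal}. Assume (1). By Propositions~\ref{prop:gauge} and~\ref{prop:compare}, the two codes become isomorphic along a sequence $t_k\to0$, after each is subdivided at heights of vertices of the other. Their lengths are monomials, so the exponents agree, and (2) holds. Proposition~\ref{prop:complete} and Lemma~\ref{lem:cone} show that (2) implies (3). Clearly (3) implies (1).
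\end{proof}

The first consequence extends Birbrair's theorem to dimension three. By \cite{BMo}, a compact connected semialgebraic set is semialgebraically bi-Lipschitz homeomorphic, for the inner distance, to one whose inner and outer distances are equivalent. Define the \emph{inner Lipschitz code} of $(X,A)$ as the outer code of such a model of a small closed neighbourhood of the origin.

\begin{corollary}
Two pairs of dimension at most three are bi-Lipschitz homeomorphic for the inner distance if and only if their inner Lipschitz codes are equivalent. In that case the homeomorphism can be taken semialgebraic.
\end{corollary}

\begin{proof}
On the models, inner and outer lipeomorphisms are the same. Apply Theorem~\ref{thm:main}.
\end{proof}

Taking $X=X'=\R^3$ gives the ambient classification of surfaces, with no hypothesis of normal embedding or of isolated singularity.

\begin{corollary}
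Let $A,A'\subset\R^3$ be germs at the origin of closed semialgebraic sets. There is a bi-Lipschitz homeomorphism germ of $(\R^3,0)$ carrying $A$ onto $A'$ if and only if the codes of $(\R^3,A)$ and $(\R^3,A')$ are equivalent. In that case it can be taken semialgebraic and norm-preserving.
\end{corollary}

Finally we return to the ends studied in \cite{FS}. Let $\iota(x)=x/|x|^2$. The \emph{code at infinity} of an unbounded closed semialgebraic set $X$ is the code of the germ of $\iota(X\setminus\{0\})\cup\{0\}$ at the origin.

\begin{corollary}
Two unbounded closed semialgebraic sets of dimension at most three are outer bi-Lipschitz homeomorphic outside compact sets if and only if their codes at infinity are equivalent.
\end{corollary}

\begin{proof}
A lipeomorphism at infinity, or at the origin, changes the norm by a bounded factor. Since $|\iota(x)-\iota(y)|=|x-y|/(|x||y|)$, conjugation by $\iota$ exchanges the two kinds of lipeomorphism. Apply Theorem~\ref{thm:main}.
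\end{proof}

\end{document}
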